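\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bt}{\bm t}
\newcommand{\bx}{\bm x}
\newcommand{\bk}{\bm k}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{tho}{Theorem}[section]
\newtheorem{lemme}[tho]{Lemma}
\newtheorem{prop}[tho]{Proposition}
\newtheorem{defin}[tho]{Definition}
\newtheorem{rmk}[tho]{Remark}

\title{The Hasse principle for almost all conic bundles}
\author{Claude}
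\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract :} We consider the conic bundles $\sum_{i\le j} f_{ij}(\bt)x_ix_j=0$ over $\PP^n_\Q$, where the $f_{ij}$ are integral forms of arbitrary fixed degrees with coefficients bounded by $H$. We prove that the proportion failing the Hasse principle is $O(H^{-\delta})$ for some $\delta>0$. For $n=1$ these equations describe all non-trivial conic bundle surfaces. The Hasse principle was known to hold with probability one for diagonal equations, by work of Frei and Sofos which saves a power of $\log\log H$. We also obtain weak approximation up to level $H^\delta$ and a nearly optimal number of soluble fibres. The proof combines a mean square estimate for the number of points on many fibres at once with a lower bound for truncated singular series.

\tableofcontents

\section*{Notation}
\begin{itemize}
\item[$\bullet$] The letters $p$ and $\ell$ denote primes. We write $r\mid s^\infty$ if every prime factor of $r$ divides $s$. The $s$-part of an integer $a$ is $\prod_{p\mid s}p^{v_p(a)}$.

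\item[$\bullet$] We put $e(y)=\exp(2\pi i y)$, and $c_q(h)=\sum_{a\in(\Z/q\Z)^\times}e(ah/q)$ is the Ramanujan sum.

\item[$\bullet$] The supremum norm is $|\cdot|$, and $\|\cdot\|$ is the distance to the nearest integer vector. The cross product of vectors of length three is written $\times$.

\item[$\bullet$] A vector over a ring $A$ is primitive if its coordinates generate $A$. The set $\Omega(A)$ consists of the pairs $P=(\bt,\bx)$ of primitive vectors $\bt\in A^{n+1}$, $\bx\in A^3$. Two primitive vectors are proportional if they differ by a unit factor.

\item[$\bullet$] The symbol $\E_H$ is the average over $F\in\Z^N$ with $|F|\le H$, and the word \emph{proportion} refers to this set. If $f$ is periodic modulo $q$, then $\E f$ is its average over $(\Z/q\Z)^N$. For $q\le H$ we have $\E_Hf=\E f+O(q\max|f|/H)$, and $\E_H f\ll\E f$ if $f\ge0$.

\item[$\bullet$] Implied constants may depend on $n$, on the type $\bm d$, and on the fixed parameters $\eta,\gamma,\eps$. We always assume that $H$ is large.
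\end{itemize}

\section{Introduction}

\paragraph{Setting and first definitions.}
Let $n\ge1$. A \emph{type} is a triple $\bm d=(d_0,d_1,d_2)$ of integers of the same parity with $0\le d_0\le d_1\le d_2$ and $d_2\ge1$. We put $d_{ij}=(d_i+d_j)/2$ and $D=d_0+d_1+d_2$, and we note that $d_{j2}\ge1$ for every $j$. A form of type $\bm d$ is a polynomial
\begin{equation}\label{eq:F}
F(\bt,\bx)=\sum_{0\le i\le j\le2}f_{ij}(t_0,\dots,t_n)\,x_ix_j ,
\end{equation}
where $f_{ij}$ is homogeneous of degree $d_{ij}$. We identify $F$ with the vector of its $N$ coefficients. Thus $F(P)=F\cdot\nu(P)$, where $\nu(P)$ is the vector of monomials evaluated at $P=(\bt,\bx)$.

Let $\mathbb F_{\bm d}$ be the $\PP^2$-bundle over $\PP^n$ obtained from $(\mathbb A^{n+1}\smallsetminus 0)\times(\mathbb A^3\smallsetminus0)$ by identifying $(\bt,\bx)$ with $(\lambda\bt,(\mu\lambda^{(d_0-d_i)/2}x_i)_i)$ for all units $\lambda,\mu$. The equation $F=0$ defines a hypersurface $X_F\subset\mathbb F_{\bm d}$, fibred in conics over $\PP^n$ and smooth for general $F$. The type $(d,d,d)$ gives the hypersurfaces of bidegree $(d,2)$ in $\PP^n\times\PP^2$, which are Fano only if $d\le n$. When $n=1$, a smooth $X_F$ has $D$ singular geometric fibres. Every conic bundle surface over $\PP^1_\Q$ which has no section and is not a product is of this form (see \cite{FLS}).

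\paragraph{The conjecture of Colliot-Th\'el\`ene and Sansuc.}
Colliot-Th\'el\`ene and Sansuc conjectured that the Brauer--Manin obstruction explains every failure of the Hasse principle on a geometrically rational surface, and Colliot-Th\'el\`ene \cite{CT03} extended this to rationally connected varieties. For conic bundle surfaces the conjecture follows from Schinzel's hypothesis \cite{CTS,CTSD}. It is known unconditionally in special cases, notably when there are few singular fibres \cite{CTSSD,CT90} and when they all lie over rational points \cite{BMS}. It is open in general.

Poonen and Voloch \cite{PV} proposed to study the Hasse principle for random equations. The closest results are collected below, with $H$ the size of the coefficients.

\begin{center}
\begin{tabular}{|p{5.1cm}|p{4.9cm}|p{3.7cm}|}
\hline Family & Result & Author(s)\\
\hline Fano hypersurfaces of dimension at least $3$ & Hasse principle for $100\%$ & Browning--Le Boudec--Sawin \cite{BLS}\\
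\hline Cubic surfaces & proportion of failures $O((\log H)^{-1/144})$ & Browning--Zanoli \cite{BZ}\\
\hline Norm equations $N_{K/\Q}(\bm y)=f(t)$ with $K$ fixed & Hasse principle for $100\%$ (integral, resp.\ rational, points) & Browning--Sofos--Ter\"av\"ainen \cite{BST}, Diao \cite{Diao}\\
\hline $f_0(t)x_0^2+f_1(t)x_1^2=f_2(t)x_2^2$ & a positive proportion have a rational point & Skorobogatov--Sofos \cite{SS}\\
\hline The same, with prescribed factorisations of the $f_i$ & proportion of failures at most $(\log\log H)^{-\alpha}$, for any $\alpha<1$ & Frei--Sofos \cite{FS}\\
\hline
\end{tabular}
\end{center}

These results on conic bundles concern diagonal equations, which form a subspace of positive codimension among the forms \eqref{eq:F}. One can diagonalise $F$ by completing squares. However, the new coefficients are built from an entry, a minor and the determinant of one matrix, so statements about random diagonal equations do not apply to them.

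\paragraph{Main results.}
Let $\rho_p$ be the Haar measure of the set of $F\in\Z_p^N$ with $X_F(\Q_p)\ne\emptyset$. Let $\rho_\infty$ be the normalised Lebesgue measure of the set of $F\in[-1,1]^N$ with $X_F(\R)\neq\emptyset$.

\begin{tho}\label{THA}
Fix $n\ge1$ and a type $\bm d$. There exists $\delta>0$ such that
\[
\#\{F\in\Z^N:\ |F|\le H,\ X_F(\mathbb A_\Q)\ne\emptyset,\ X_F(\Q)=\emptyset\}\ll H^{N-\delta}.
\]
Moreover, the proportion of $F$ with $X_F(\Q)\neq\emptyset$ tends to $\rho_\infty\prod_p\rho_p$, which is positive.
\end{tho}

The first assertion follows from a more precise statement. We fix a Riemannian metric on $\mathbb F_{\bm d}(\R)$.

\begin{tho}\label{THB}
Fix $n\ge 1$ and a type $\bm d$. There exists $\eta_0>0$ such that, for all $\eta\in(0,\eta_0]$ and $\eps>0$, there is $\delta>0$ for which the following holds for all $F$ outside a set of proportion $O(H^{-\delta})$.

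Let $(P_v)\in X_F(\mathbb A_\Q)$ and let $b_0\le H^\delta$ be a positive integer. Then there are at least $H^{\eta(n+1-\eps)}$ points of $\PP^n(\Q)$, with coprime coordinates at most $H^\eta$ in absolute value, whose fibre contains a rational point which is congruent to $(P_p)_p$ modulo $b_0$ and lies within $H^{-\delta}$ of $P_\infty$.
\end{tho}

\begin{rmk}
There are only $O(H^{\eta(n+1)})$ fibres of this height, so the exponent is optimal up to $\eps$. The theorem does not produce infinitely many soluble fibres on an individual $X_F$. It also gives no information on the diagonal subfamily, so it does not contain the results of \cite{FS}. We have not optimised $\delta$.
\end{rmk}

\noindent\textbf{Outline of the proof :} Soluble conics have density zero \cite{Serre}, so no bounded set of fibres will suffice. We count the zeros $(\bt,\bx)$ of $F$ with $\bt$ of size a small power of $H$, and with $\bx$ slightly too small for a given fibre to be likely to contain one. This restriction controls the second moment on a single fibre, and the number of fibres makes up for the loss. Section \ref{sec:local} contains local estimates. In section \ref{sec:series} we bound truncated singular series from below outside a set of polynomially small density. In section \ref{sec:variance} we compare the count with its major arc approximation in mean square. This approximation is evaluated in section \ref{sec:main}, and the theorems are deduced in section \ref{sec:proof}.

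The comparison of a global count with a localised one, on average over the coefficients, follows Browning, Le Boudec and Sawin \cite{BLS}. Averaging over many fibres with a smooth weight on the coefficients is used by Frei and Sofos \cite{FS}, with Hilbert symbols in place of points. Discarding points that lie on lines of small height, and bounding successive minima by products of linear forms, are devices of Browning and Zanoli \cite[\S2]{BZ}, who build on earlier work of Zanoli.

\section{Local estimates}\label{sec:local}

If $P\in\Omega(\Z/q\Z)$, then $\nu(P)$ is primitive, since for each $p\mid q$ one of the monomials $t_k^{d_i}x_i^2$ is a unit at $p$. The same holds over $\Z$. We write $\nabla F$ for the gradient in all $n+4$ variables, and
\[
\cR=\{(\bt,\bx)\in\R^{n+4}:\ 1/2\le|\bt|\le2,\ 1/2\le|\bx|\le2\}.
\]
On $\cR$ we have $|\nu(P)|\asymp1$. We call a real pair $P$ \emph{normalised} if $|\bt|=|\bx|=1$.

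\begin{lemme}\label{lem:disc}
There exist $c>0$ and a non-zero integral polynomial $\cD$ in the coefficients of $F$ with the following properties.
\begin{enumerate}
\item[$(i)$] If $F\in\Z_p^N$ and $P\in\Omega(\Z_p)$, then $v_p(\nabla F(P))\le v_p(\cD(F))$. If $F\in[-1,1]^N$ and $P$ is normalised, then $|\nabla F(P)|\gg|\cD(F)|$.
\item[$(ii)$] Let $1\le K,r\le H$ with $r$ an integer. The proportion of $F$ with $|\cD(F/H)|\le1/K$ is $\ll K^{-c}$, and the proportion with $r\mid\cD(F)$ is $\ll r^{-c}$.
\end{enumerate}
\end{lemme}
\begin{proof}
The monomials have no common zero on $(\mathbb A^{n+1}\smallsetminus 0)\times(\mathbb A^3\smallsetminus0)$. By Bertini's theorem and the identity $\sum x_i\,\partial F/\partial x_i=2F$, the gradient of the form with indeterminate coefficients has no zero there. We apply the Nullstellensatz over the field generated by these coefficients and clear denominators. This gives $\cD\ne0$ and an exponent $u$ such that every $\cD(F)(t_kx_i)^u$ lies in the ideal of $\Z[F,\bt,\bx]$ generated by the partial derivatives. Assertion $(i)$ follows.

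For any non-zero integral polynomial $\cD$, the set of $F$ in $\Z_p^N$ or in $[-2,2]^N$ with $|\cD(F)|_v\le\xi$ has measure $\ll\xi^{c'}$ for some $c'>0$, uniformly in the place $v$. This is seen by induction on the number of variables. If $\cD$ has degree $k\ge1$ in the last variable, then either the leading coefficient is at most $\xi^{1/2}$, or the last variable is within $\xi^{1/(2k)}$ of one of $k$ roots. The first part of $(ii)$ follows because $\cD$ varies by $O(1/H)$ on cubes of side $1/H$. For the second part, the Chinese remainder theorem gives the bound $O(1)^{\omega(r)}r^{-c'}\ll r^{-c'/2}$.
\end{proof}

\begin{lemme}\label{lem:ver}
Let $P=(\bt,\bx)$ and $P'=(\bt,\bx')$ have the same first component.
\begin{enumerate}
\item[$(i)$] If $P,P'\in\Omega(\Z/q\Z)$ and $\nu(P),\nu(P')$ are proportional, then $\bx\times\bx'=0$, so $\bx,\bx'$ are proportional.
\item[$(ii)$] If $P,P'\in\cR$, then $|\bx\times\bx'|\ll|\nu(P)\wedge\nu(P')|$.
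\end{enumerate}
\end{lemme}
\begin{proof}
In $(ii)$ we may assume that $\theta=|\nu(P)\wedge\nu(P')|$ is small. Then $\nu(P')=\lambda\nu(P)+O(\theta)$ with $|\lambda|\asymp1$. Choose $k,i$ with $|t_k|,|x_i|\ge1/2$. The monomials $t_k^{d_{ij}}x_ix_j$, for $j=0,1,2$, give $x_i'\bx'=\lambda x_i\bx+O(\theta)$. We conclude by taking the cross product with $\bx'$. For $(i)$ we argue in the same way modulo each prime power dividing $q$, with $t_k$ and $x_i$ units.
\end{proof}

The terms of the singular series are
\[
A_q(F)=\frac1{\#\Omega(\Z/q\Z)}\sum_{P\in\Omega(\Z/q\Z)}c_q(F(P)).
\]
They are real, multiplicative in $q$, and periodic in $F$ modulo $q$.

\begin{lemme}\label{lem:Aq}
For every prime power $p^k>1$ we have
\begin{equation}\label{eq:moments}
\E A_{p^k}=0,\qquad \E A_{p^k}^2\ll p^{-7k/4}.
\end{equation}
\end{lemme}
\begin{proof}
Put $q=p^k$. As $\nu(P)$ is primitive, orthogonality gives $\E A_q=0$. It also shows that $\E A_q^2$ is $\varphi(q)$ times the probability that $\nu(P)$ and $\nu(P')$ are proportional, for independent uniform $P,P'\in\Omega(\Z/q\Z)$.

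Suppose that they are, and put $\Delta=t_0t_1'-t_1t_0'$. Choose $l,j$ such that $t_l$ and $x_j$ are units. The form $(t_1's_0-t_0's_1)s_l^{d_{j2}-1}y_jy_2$, in the variables $(\bm s,\bm y)$, has type $\bm d$ and vanishes at $P'$. Hence it vanishes at $P$, and so $q\mid\Delta x_2$. Each of the events $p^i\mid\Delta$ and $p^i\mid x_2$ has probability $\ll p^{-i}$, and they are independent. Thus $q\mid\Delta x_2$ with probability $\ll kp^{-k}$. Given $\bt,\bt',\bx$, Lemma \ref{lem:ver} confines $\bx'$ to one point of $\PP^2(\Z/q\Z)$, which has probability at most $q^{-2}$. Therefore $\E A_q^2\ll kp^{-2k}$.
\end{proof}

\section{A lower bound for truncated singular series}\label{sec:series}

The result of this section applies to any family of real functions $A_q$ on $\Z^N$ which is multiplicative in $q$, periodic modulo $q$, and satisfies \eqref{eq:moments}. We multiply the series by a truncation of its Dirichlet inverse, as in classical zero density estimates.

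\begin{defin}
A prime power $p^k>1$ is \emph{bad} for $F$ if $|A_{p^k}(F)|>p^{-k/4}/25$. Given $Q$, we let $b_1(F)$ be the product of the primes having a bad power which is at most $Q$.
\end{defin}

By Chebyshev's inequality, $p^k$ is bad for a fraction $\ll p^{-5k/4}$ of the classes modulo $p^k$.

\begin{lemme}\label{lem:series}
Let $1\le J\le Q\le H^{1/10}$.
\begin{enumerate}
\item[$(i)$] The proportion of $F$ with a bad prime power in $(J,Q]$ is $\ll J^{-1/4}$. The proportion with $b_1(F)>J$ is $\ll J^{-1/5}$.
\item[$(ii)$] Uniformly in the integer $b\ge1$, the proportion of $F$ such that
\[
b_1(F)\mid b\qquad\text{and}\qquad\Big|\sum_{q\le Q,\ (q,b)=1}A_q(F)\Big|<\frac1{2J}
\]
is $\ll J^{-1/4}$.
\end{enumerate}
\end{lemme}
\begin{proof}
The first bound in $(i)$ is a union bound. If $b_1(F)>J$, then some $q\in(J,JQ]$ is a product of pairwise coprime bad prime powers. For a given $q$ this has proportion $\ll O(1)^{\omega(q)}q^{-5/4}\ll q^{-6/5}$, and we sum over $q$.

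For $(ii)$, put $a_{p^k}(F)=A_{p^k}(F)$ if $p\nmid b$ and $p^k$ is not bad for $F$, and $a_{p^k}(F)=0$ otherwise. Extend $a_q$ multiplicatively. From \eqref{eq:moments} and the definition of a bad prime power we get
\begin{equation}\label{eq:a}
|\E a_{p^k}|\ll p^{-3k/2},\qquad \E a_{p^k}^2\ll p^{-7k/4},\qquad \sum_{k\ge1}p^{k/8}|a_{p^k}(F)|\le\frac1{25}\sum_{k\ge1}2^{-k/8}<\frac12 .
\end{equation}
Let $q\mapsto g_q(F)$ be the Dirichlet inverse of $q\mapsto a_q(F)$. It is multiplicative, with
\begin{equation}\label{eq:g}
g_{p^k}=\sum_{r\ge1}(-1)^r\sum_{\substack{j_1+\dots+j_r=k\\ j_i\ge1}}a_{p^{j_1}}\cdots a_{p^{j_r}} .
\end{equation}
Hence $g_q$ is periodic modulo $q$, and $|a_q|,|g_q|\le1$. Put $S=\sum_{q\le Q}a_q$ and $G=\sum_{q\le J}g_q$. If $b_1(F)\mid b$, then $S(F)$ is the sum in $(ii)$. Since $|G|\le J$, every $F$ counted in $(ii)$ satisfies $|SG-1|\ge1/2$. So it is enough to prove that $\E_H(SG-1)^2\ll J^{-1/4}$.

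We have
\[
SG-1=\sum_{\substack{q_1\le Q,\ q_2\le J\\ q_1q_2>J}}a_{q_1}g_{q_2}.
\]
The square has at most $Q^4$ terms, each of period at most $Q^4$. Replacing $\E_H$ by $\E$ therefore costs $O(Q^8/H)=O(Q^{-2})$. Each complete average factors over the primes. Rankin's trick bounds the resulting sum by $J^{-1/4}\prod_{p\le Q}E_p$, where
\[
E_p=\sum_{k_1,\dots,k_4\ge0}p^{(k_1+\dots+k_4)/8}\,\big|\E\, a_{p^{k_1}}g_{p^{k_2}}a_{p^{k_3}}g_{p^{k_4}}\big| .
\]
The coefficient of $z^r$ in $(1+z)^2(1-z)^{-2}$ is $4r$ for $r\ge1$. Inserting \eqref{eq:g} thus gives
\[
E_p\le1+\sum_{r\ge1}4r\sum_{j_1,\dots,j_r\ge1}p^{(j_1+\dots+j_r)/8}\,\big|\E\, a_{p^{j_1}}\cdots a_{p^{j_r}}\big| .
\]
By the first bound in \eqref{eq:a}, the term $r=1$ is $\ll p^{-11/8}$. For $r\ge2$ we apply the Cauchy--Schwarz inequality to two factors and the last bound in \eqref{eq:a} to the others. The inner sum is then $\ll2^{-r}p^{-3/2}$. Hence $E_p=1+O(p^{-11/8})$, and the product is bounded.
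\end{proof}

\section{Counting points in mean square}\label{sec:variance}

Fix $\eta\in(0,\eta_0]$ and $\gamma\in(0,1/4]$. Let $C_0\ge5$ be a constant depending only on $n$, to be chosen in Lemma \ref{lem:main}. We put
\[
B=H^\eta/2,\qquad V=B^\gamma,\qquad Q=V^{1/C_0},\qquad\cN=B^{n+1}V^{-2},
\]
\[
Y=HB^{D/2}V^{-2},\qquad U_i=YB^{-d_i/2},\qquad U=(U_0U_1U_2)^{1/3},\qquad L=U_2/B .
\]
The letter $W$ denotes a quantity of the form $B^{O(1)}$, which may change at each occurrence and whose exponent depends only on $n$ and $\bm d$. We choose $\eta_0$ so small that all of these are at most $H^{1/100}$. The numbers $Y,U_i,U,L$ all lie between $H/W$ and $HW$.

For $P=(\bt,\bx)$ we write $\tilde P=(\tilde\bt,\tilde\bx)$, with $\tilde\bt=\bt/B$ and $\tilde x_i=x_i/U_i$. Then $P$ and $\tilde P$ define the same point of $\mathbb F_{\bm d}(\R)$, and
\begin{equation}\label{eq:scale}
\nu(P)=Y^2\nu(\tilde P),\qquad U^3=HY^2V^{-2}.
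\end{equation}
So we expect about $V^{-2}$ zeros with $\tilde P\in\cR$ on each fibre, and about $\cN$ in total. For $\bk\in\Z^3$ we put $|\bk|_*=\max_i|k_i|U_i/U$, and we write $\bx^\perp=\{\bk\in\Z^3:\bk\cdot\bx=0\}$.

\begin{defin}\label{def:adm}
A point $P\in\Omega(\Z)$ is \emph{admissible} if $\tilde P\in\cR$ and
\begin{enumerate}
\item[$(A1)$] $t_0\ne0$;
\item[$(A2)$] $x_2=m\ell$, with $m$ a non-zero integer and $\ell$ a prime in $(L,2L]$;
\item[$(A3)$] every non-zero $\bk\in\bx^\perp$ satisfies $|\bk|_*>U^{1/2}/V$.
\end{enumerate}
\end{defin}

In $(A2)$ we have $|m|\le2B$, so $\ell$ and $m$ are determined by $x_2$.

Let $\cQ$ be a set of positive integers containing all $q\le Q$ and no $q>Q^2$. Let $\Phi(y)=(\sin\pi y/\pi y)^2$ be the Fej\'er kernel, and put $\Xi=HY^2/Q$. We approximate the indicator function of $h=0$ by
\begin{equation}\label{eq:delta}
\delta^\sharp(h)=\frac1\Xi\,\Phi\Big(\frac h\Xi\Big)\sum_{q\in\cQ}c_q(h),\qquad\text{which satisfies}\quad|\delta^\sharp(h)|\le\frac{Q^5}{HY^2}.
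\end{equation}
For a set $\cS$ of admissible points, we define
\[
R_\cS(F)=\#\{P\in\cS:F(P)=0\},\qquad R^\sharp_\cS(F)=\sum_{P\in\cS}\delta^\sharp(F(P)).
\]

\begin{prop}\label{prop:var}
Uniformly in $\cS$ and $\cQ$, we have $\E_H|R_\cS-R_\cS^\sharp|^2\ll H^\eps\cN^2/Q$ for every $\eps>0$.
\end{prop}

We prove this in four steps. Let $r_{\bt}$ and $r^\sharp_{\bt}$ be the contributions to $R_\cS$ and $R^\sharp_\cS$ of the points with first component $\bt$. Fix a Schwartz function $w\ge0$ on $\R^N$, with $w\ge1$ on $[-1,1]^N$ and with Fourier transform supported in $[-1,1]^N$. We put
\[
\langle f,g\rangle=H^{-N}\sum_{F\in\Z^N}w(F/H)f(F)g(F),
\]
so that $\E_Hf^2\ll\langle f,f\rangle$.

\paragraph{Step 1 : geometry of numbers.}
The lattices $\{(x_iU/U_i)_i:\bx\in\Z^3\}$ and $\{(k_iU_i/U)_i:\bk\in\Z^3\}$ are dual to each other and have covolume $1$. In either one, the sublattice orthogonal to a primitive vector of the other has covolume equal to the length of that vector. Moreover, a plane lattice of covolume $\Delta$ has $O(1+\rho^2/\Delta)$ primitive vectors of length at most $\rho$. Therefore, for primitive $\bk$, and for primitive $\bx$ with $|\tilde\bx|\asymp1$, we have
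\begin{align}
\#\{\bx'\text{ primitive}:\ \bk\cdot\bx'=0,\ |\tilde\bx'|\le2\}&\ll1+U^2/|\bk|_*,\label{eq:gon1}\\
\#\{\bk'\in\bx^\perp\text{ primitive}:\ |\bk'|_*\le\kappa\}&\ll1+\kappa^2/U.\label{eq:gon2}
\end{align}
By Minkowski's second theorem, $\bx^\perp$ has a basis with $|\bk_1|_*|\bk_2|_*\asymp U$. If $(A3)$ holds, then
\begin{equation}\label{eq:basis}
|\bk_1|_*,\ |\bk_2|_*\ll U^{1/2}V.
\end{equation}

\begin{lemme}\label{lem:A3}
The number of primitive $\bx$ with $|\tilde\bx|\le2$ which fail $(A3)$ is $\ll U^3/V^2$.
\end{lemme}
\begin{proof}
We sum \eqref{eq:gon1} over primitive $\bk$ with $|\bk|_*\le U^{1/2}/V$. Those with $|\bk|_*\le H^{1/4}$ contribute at most $WH^{11/4}$. For $\kappa\ge H^{1/4}$ there are $O(\kappa^3)$ vectors with $\kappa<|\bk|_*\le2\kappa$, and they contribute $O(U^2\kappa^2)$. We sum over dyadic $\kappa$.
\end{proof}

\paragraph{Step 2 : two points on the same fibre.}

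\begin{lemme}\label{lem:diag}
For every $\bt$ we have $\langle r_{\bt},r_{\bt}\rangle\ll V^{-2}\log H$.
\end{lemme}
\begin{proof}
Let $P=(\bt,\bx)$ and $P'=(\bt,\bx')$ be admissible, and let $\Lambda=\{F\in\Z^N:F(P)=F(P')=0\}$. We first show that the real span of $\Lambda$ is generated by vectors of $\Lambda$ of norm $O(H)$.

As $\bt$ is primitive, the map $F\mapsto F(\bt,\cdot)$ sends $\Z^N$ onto the integral quadratic forms. Its real kernel is spanned by the products of $t_ks_l-t_ls_k$ with monomials, which have norm $O(B)$. Suppose that an integral form $\sum A_{ij}y_iy_j$ satisfies
\begin{equation}\label{eq:box}
|A_{ij}|\ll HB^{d_{ij}}.
\end{equation}
If $|t_k|\ge B/2$, it has the real preimage $\sum A_{ij}(s_k/t_k)^{d_{ij}}y_iy_j$, of norm $O(H)$. Reducing an integral preimage modulo the kernel, we find one within $O(B)$ of this. It thus suffices to span the quadratic forms vanishing at $\bx$ and $\bx'$ by integral forms vanishing there and satisfying \eqref{eq:box}.

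Let $\bk$ and $\bk'$ run over bases of $\bx^\perp$ and $\bx'^\perp$ satisfying \eqref{eq:basis}. If $\bx'=\pm\bx$, we take the forms $(\bk\cdot\bm y)y_j$, whose coefficients are at most $WH^{1/2}$. Otherwise we take the four products $(\bk\cdot\bm y)(\bk'\cdot\bm y)$. They span the required space, as one sees in real coordinates in which $\bx$ and $\bx'$ are two basis vectors. By \eqref{eq:scale}, their coefficients satisfy
\[
|A_{ij}|\ll UV^2\,\frac{U^2}{U_iU_j}=HB^{d_{ij}} .
\]

This proves the claim, and it follows that $\sum_{F\in\Lambda}w(F/H)\ll H^{\operatorname{rank}\Lambda}/\det\Lambda$. If $\bx'=\pm\bx$, then $\det\Lambda\asymp Y^2$, and these pairs contribute $\ll U^3/(HY^2)=V^{-2}$.

Otherwise write $\bx\times\bx'=g\bk$ with $\bk$ primitive and $g\ge1$. The determinant of $\Lambda$ is the Euclidean length of $\nu(P)\wedge\nu(P')$ divided by the greatest common divisor of its coordinates. That divisor divides $g$, by Lemma \ref{lem:ver}$(i)$. Lemma \ref{lem:ver}$(ii)$ now gives
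\[
\det\Lambda\gg\frac{Y^4|\tilde\bx\times\tilde\bx'|}{g}=\frac{Y^4|\bk|_*}{U^2}.
\]
Here $U^{1/2}/V<|\bk|_*\ll U^2$. We sum over $\bx$, over $\bk\in\bx^\perp$ in dyadic ranges $|\bk|_*\asymp\kappa$, and over $\bx'$. By \eqref{eq:gon1} and \eqref{eq:gon2}, the contribution is
\[
\ll\frac{U^3}{H^2Y^4}\sum_\kappa\Big(1+\frac{\kappa^2}U\Big)\frac{U^4}{\kappa^2}\ll\frac{U^6}{H^2Y^4}(V^2+\log H)\ll V^{-2}\log H.\qedhere
\]
\end{proof}

\paragraph{Step 3 : two points on different fibres.}
The following lemma is the reason for condition $(A2)$.

\begin{lemme}\label{lem:cone}
Consider the quadruples $(\ell,\ell',\bm v,\bm v')$, where $\ell,\ell'\in(L,2L]$ are primes, $\bm v\in(\Z/\ell\Z)^3$ and $\bm v'\in(\Z/\ell'\Z)^3$ lie on the cone $v_0v_2=v_1^2$, and
\[
\|\bm v/\ell+\bm v'/\ell'\|\le W/H .
\]
There are at most $WH^3$ of them, and at most $WH^2$ in which $\bm v$ or $\bm v'$ is zero.
\end{lemme}
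\begin{proof}
If $\bm v'=0$, then $\bm v$ has a representative of norm at most $W$. This and symmetry give the second bound. If $\ell=\ell'$, there are $\ell^2$ choices for $\bm v$ and at most $W$ for $\bm v+\bm v'$, so at most $WH^3$ quadruples.

If $\ell\ne\ell'$, there is an integer vector $\bm h\equiv\ell'\bm v+\ell\bm v'\pmod{\ell\ell'}$ with $|\bm h|\le WH$. It determines $\bm v$ and $\bm v'$ once the primes are known, and $\ell\ell'$ divides $h_0h_2-h_1^2$. When this integer is non-zero it has $O(1)$ prime factors above $L$, which gives at most $WH^3$ quadruples. By the divisor bound it vanishes for at most $WH$ vectors $\bm h$, and there are at most $WH^2$ pairs of primes.
\end{proof}

\begin{lemme}\label{lem:off}
If $\Delta=t_0t_1'-t_1t_0'\ne0$, then $\langle r_{\bt}-r_{\bt}^\sharp,\ r_{\bt'}-r_{\bt'}^\sharp\rangle\ll H^\eps V^{-4}/Q$.
\end{lemme}
\begin{proof}
Since $\Phi$ is the Fourier transform of $(1-|\xi|)_+$, we have $\mathbf 1_{h=0}-\delta^\sharp(h)=\int_0^1\psi(\alpha)e(\alpha h)\,\mathrm d\alpha$ for $h\in\Z$, where
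\[
\psi(\alpha)=1-\sum_{q\in\cQ}\ \sum_{a\in(\Z/q\Z)^\times}\big(1-\Xi\|\alpha-a/q\|\big)_+ .
\]
The summands have disjoint supports, because $\Xi>2Q^4$. Hence
\begin{equation}\label{eq:psi}
0\le\psi\le1,\qquad\psi(a/q+\alpha_1)\le\Xi|\alpha_1|\quad\text{if }q\le Q .
\end{equation}
Write $\nu=\nu(\bt,\bx)$ and $\nu'=\nu(\bt',\bx')$. By Poisson summation in $F$, the quantity to be estimated is
\begin{equation}\label{eq:int}
\ll\sum_{\bx,\bx'}\ \iint_{\|\alpha\nu+\beta\nu'\|\le1/H}\psi(\alpha)\psi(\beta)\,\mathrm d\alpha\,\mathrm d\beta ,
\end{equation}
where $P=(\bt,\bx)$ and $P'=(\bt',\bx')$ are admissible and $\alpha,\beta\in\R/\Z$.

\medskip\noindent\emph{Locating $\alpha$ and $\beta$.} Write $x_2=m\ell$ and $x_2'=m'\ell'$, and put
\[
E=\Delta t_0^{d_2}m,\qquad E'=\Delta (t_0')^{d_2}m'.
\]
These are non-zero integers of size at most $W$, so they are coprime to $\ell\ell'$. For $j=0,1,2$, the form
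\[
G_j(\bm s,\bm y)=(t_1's_0-t_0's_1)s_0^{d_{j2}-1}y_jy_2
\]
has type $\bm d$ and norm $O(B)$. It satisfies $G_j(P')=0$ and $G_j(P)=\Delta t_0^{d_{j2}-1}x_jx_2$. Taking its scalar product with $\alpha\nu+\beta\nu'$ and multiplying by a power of $t_0$, we find that $\|\alpha E\ell\,\bx\|\le W/H$.

Let $\bm h$ be the integer vector nearest to $\alpha E\ell\,\bx$. Then $\bm h\times\bx$ lies in $\bx^\perp$ and has norm at most $W$, so it vanishes by $(A3)$. Thus $\bm h=a\bx$ for an integer $a$. The same argument applies to $\beta$, and we obtain
\begin{equation}\label{eq:near}
\Big|\alpha-\frac a{E\ell}\Big|\le\frac W{H^3},\qquad\Big|\beta-\frac{a'}{E'\ell'}\Big|\le\frac W{H^3},\qquad\Big\|\frac{a\nu}{E\ell}+\frac{a'\nu'}{E'\ell'}\Big\|\le\frac WH .
\end{equation}
Here $a$ is taken modulo $E\ell$ and $a'$ modulo $E'\ell'$.

\medskip\noindent\emph{The case where $\ell\nmid a$ or $\ell'\nmid a'$.} There are at most $W$ choices of $m$ and $m'$. We fix them, and with them $E$ and $E'$. Put
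\[
\bm v=aE'\big(t_0^{d_0}x_0^2,\ t_0^{d_{01}}x_0x_1,\ t_0^{d_1}x_1^2\big)\bmod\ell,
\]
and define $\bm v'$ symmetrically. We multiply the last inequality of \eqref{eq:near} by $EE'$ and keep the three corresponding coordinates. This shows that $(\ell,\ell',\bm v,\bm v')$ is a quadruple as in Lemma \ref{lem:cone}.

Since $\bx$ is primitive, $(x_0,x_1)$ is non-zero modulo $\ell$. So $\bm v=0$ if and only if $\ell\mid a$, and $\bm v=0$ arises from at most $WH^2$ triples $(x_0,x_1,a)$. A non-zero $\bm v$ determines $(x_0:x_1)$ modulo $\ell$, and then $(x_0,x_1)$ determines $a$ modulo $\ell$. So it arises from at most $WH$ triples. As $\bm v$ and $\bm v'$ are not both zero, the number of $(\bx,\bx',a,a')$ is at most
\[
WH^3\cdot H\cdot H+WH^2\cdot H\cdot H^2\le WH^5 .
\]
By \eqref{eq:near}, each accounts for an area at most $W/H^6$. This case contributes at most $W/H$ to \eqref{eq:int}, which is acceptable.

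\medskip\noindent\emph{The case where $\ell\mid a$ and $\ell'\mid a'$.} The last vector in \eqref{eq:near} now has denominator dividing $EE'$, so it is integral. As $\nu$ and $\nu'$ are primitive, the two fractions have the same reduced denominator $q$, which divides $E$. Moreover $\nu$ and $\nu'$ are proportional modulo $q$, and each fraction determines the other. There are thus at most $q$ pairs of fractions for each $q$.

Let $\alpha_1$ and $\beta_1$ be the differences between $\alpha,\beta$ and these fractions. By \eqref{eq:near} we have $|\alpha_1\nu+\beta_1\nu'|<1/2$, so the condition in \eqref{eq:int} becomes $|\alpha_1\nu+\beta_1\nu'|\le1/H$. Put $\theta=|\nu\wedge\nu'|/Y^4$. Then $\theta\ll1$. We also have $\theta\ge1/W$, because $G_2\cdot\nu'=0$ while $|G_2\cdot\nu|\ge L^2$.

The region of integration has area $\ll(H^2Y^4\theta)^{-1}$, and on it $|\alpha_1|\ll(HY^2\theta)^{-1}$. Hence \eqref{eq:psi} gives $\psi(\alpha)\ll q/(Q\theta)$, both for $q\le Q$ and for $q>Q$. The contribution to \eqref{eq:int} is therefore
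\begin{equation}\label{eq:true}
\ll\frac1{QH^2Y^4}\sum_{\bx}\ \sum_{q\mid E}\ \sum_{\bx'}\frac{q^2}{\theta^2},
\end{equation}
where $\bx'$ is restricted by the proportionality of $\nu$ and $\nu'$ modulo $q$.

Fix $\bx$, $q$ and a dyadic range $\theta\asymp\Theta$, and let $\bx''$ be one of the corresponding $\bx'$. By Lemma \ref{lem:ver}, all of them lie in $\Z\bx''+q\Z^3$, which has index $q^2$, and satisfy $|\tilde\bx'\times\tilde\bx''|\ll\Theta$. Thus $\tilde\bx'$ lies in a cylinder of length $O(1)$ and radius $O(\Theta)$. Since $q/U_i\le W/H\le\Theta$, there are $O(U^3\Theta^2/q^2)$ such $\bx'$. By the divisor bound, \eqref{eq:true} is $\ll H^\eps U^6/(QH^2Y^4)=H^\eps V^{-4}/Q$.
\end{proof}

\paragraph{Step 4 : returning to $R_\cS$.}
By \eqref{eq:delta} and \eqref{eq:scale} we have $|r_{\bt}^\sharp|\ll Q^5V^{-2}\le V^{-1}$. Together with Lemma \ref{lem:diag} and the Cauchy--Schwarz inequality, this gives
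\[
\langle r_{\bt}-r_{\bt}^\sharp,\ r_{\bt'}-r_{\bt'}^\sharp\rangle\ll V^{-2}\log H
\]
for all $\bt,\bt'$. By $(A1)$ there are $O(B^{2n+1})$ pairs with $\Delta=0$. They contribute $\ll\cN^2V^2B^{-1}\log H$, which is acceptable since $V^2Q\le B$. Applying Lemma \ref{lem:off} to the other $O(B^{2n+2})$ pairs proves Proposition \ref{prop:var}.\qed

\section{Computing the main term}\label{sec:main}

A \emph{datum} is a triple $(b,P^*,\cK)$, where $b\le Q^{1/2}$ is a positive integer, $P^*\in\Omega(\Z/b\Z)$, and $\cK\subset\cR$ is a cube with sides parallel to the axes. To a datum we attach the sets
\[
\cS=\{P\text{ admissible}:\ P\equiv P^*\ (\mathrm{mod}\ b),\ \tilde P\in\cK\},
\]
\[
\cQ=\{q_1q_2:\ q_1,q_2\le Q,\ q_1\mid b^\infty,\ (q_2,b)=1\}.
\]
Let $A^*_q(F)$ be the average of $c_q(F(P))$ over those $P\in\Omega(\Z/qb\Z)$ which reduce to $P^*$. It is multiplicative in $q$, and it equals $A_q(F)$ when $(q,b)=1$. We put
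\[
\mathfrak S(F)=\sum_{q\in\cQ}A_q^*(F),\qquad\mathfrak I(F)=Q\int_\cK\Phi\Big(\frac{QF(y)}H\Big)\mathrm dy,\qquad\kappa_b=\frac{\sum_{L<\ell\le2L}1/\ell}{\zeta(n+1)\zeta(3)\,\#\Omega(\Z/b\Z)} .
\]
By the prime number theorem, $\kappa_b\gg b^{-n-4}/\log H$.

\begin{lemme}\label{lem:main}
If $C_0$ is large enough, then for every datum and all $|F|\le H$ we have
\[
R_\cS^\sharp(F)=\cN\big(\kappa_b\,\mathfrak I(F)\,\mathfrak S(F)+O(1/Q)\big).
\]
\end{lemme}
\begin{proof}
For each prime $\ell\in(L,2L]$, consider the points $P=(\bt,(x_0,x_1,m\ell))$ with $\bt$ and $(x_0,x_1,m)$ primitive, $P\equiv P^*\pmod b$ and $\tilde P\in\cK$. This lists every point of $\cS$ once. The other entries have $t_0=0$, or $m=0$, or $\ell\mid(x_0,x_1)$, or they fail $(A3)$. By Lemma \ref{lem:A3} there are $O(B^{n+1}U^3/V^2)$ such entries. By \eqref{eq:delta}, including them changes $R^\sharp_\cS$ by $O(\cN Q^5/V^2)$.

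Fix $\ell$, an integer $q\in\cQ$, and a class in $\Omega(\Z/qb\Z)$. We have $\ell\nmid qb$ and $qb\le Q^3$. Each coordinate of $\tilde P$ runs through a grid of mesh $O(1/B)$. The function $y\mapsto\Phi(QF(y)/H)$ is bounded, with derivatives $O(Q)$. We detect the two primitivity conditions by M\"obius inversion, discard the divisors exceeding $B^{1/2}$, and compare the remaining sums with integrals. The sum of $\Phi(QF(\tilde P)/H)$ over the given class is then
\[
\frac{B^{n+1}U^3}{\ell}\left(\frac{\int_\cK\Phi(QF(y)/H)\,\mathrm dy}{\zeta(n+1)\zeta(3)\,\#\Omega(\Z/qb\Z)}+O(Q^4B^{-1/2})\right).
\]
By \eqref{eq:scale} we have $F(P)/\Xi=QF(\tilde P)/H$ and $B^{n+1}U^3/\Xi=Q\cN$. We multiply by $c_q(F(P))/\Xi$, and sum over the classes reducing to $P^*$, over $q$ and over $\ell$. This gives the stated main term with an error $\ll\cN Q^{O(1)}B^{-1/2}$, where the exponent depends only on $n$. As $Q\le B^{1/(4C_0)}$, the lemma follows.
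\end{proof}

\paragraph{Contribution of the primes dividing $b$.}

\begin{lemme}\label{lem:padic}
Suppose that for every $p\mid b$ we have $v_p(b)>v_p(\cD(F))$, and that $P^*$ is congruent modulo $p^{v_p(b)}$ to a zero $P_p\in\Omega(\Z_p)$ of $F$. Then
\[
|\mathfrak S(F)|\ge\Big|\sum_{q\le Q,\ (q,b)=1}A_q(F)\Big| .
\]
\end{lemme}
\begin{proof}
Let $k=v_p(b)$ and $u=v_p(\nabla F(P_p))$, so that $u<k$ by Lemma \ref{lem:disc}. Taylor's formula gives
\[
F(P_p+p^k\bm z)=p^{k+u}\big(\bm h\cdot\bm z+pG(\bm z)\big),
\]
with $\bm h$ primitive and $G$ a polynomial over $\Z_p$. By Hensel's lemma, this is uniformly distributed in $p^{k+u}\Z_p$ when $\bm z$ is uniformly distributed in $\Z_p^{n+4}$. Hence $A^*_{p^j}(F)=\varphi(p^j)$ for $j\le k+u$, and $A^*_{p^j}(F)=0$ for larger $j$. The integer $b'=\prod_{p\mid b}p^{k+u}$ is at most $b^2\le Q$. So the sum over $q_1$ in $\mathfrak S(F)$ equals $\sum_{q_1\mid b'}\varphi(q_1)=b'\ge1$.
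\end{proof}

\paragraph{Contribution of the real place.}

\begin{lemme}\label{lem:real}
Let $K$ be large, with $K^3\le Q$. Suppose that $|F|\le H$ and $|\cD(F/H)|>1/K$. Let $P_\infty$ be a normalised real zero of $F$, and suppose that $\cK$ contains all points within $K^{-2}/4$ of $P_\infty$. Then $\mathfrak I(F)\gg K^{-4(n+3)}$.
\end{lemme}
\begin{proof}
Put $f=F/H$. By Lemma \ref{lem:disc}, some partial derivative of $f$ has size $\gg1/K$ at $P_\infty$, and hence at all points within $K^{-2}/4$ of it. Move the other $n+3$ coordinates by at most $K^{-4}$. Then $f=O(K^{-4})$, so $f$ has a zero within $O(K^{-3})$ in the remaining direction. Around this zero, $|f|\le1/(2Q)$ on a segment of length $\gg1/Q$ contained in $\cK$. We conclude because $\Phi\ge0$ everywhere and $\Phi\ge4/\pi^2$ on $[-1/2,1/2]$.
\end{proof}

\section{Proof of Theorems \ref{THA} and \ref{THB}}\label{sec:proof}

We keep the parameters of section \ref{sec:variance}. Recall that $b_1(F)$ is the product of the primes having a bad power which is at most $Q$.

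\begin{prop}\label{prop:final}
There is a constant $C$, depending only on $n$ and $\bm d$, such that the following holds with $K=Q^{1/C}$, for all $F$ outside a set of proportion $O(K^{-\min(c,1/5)})$.

Let $b_0\le K$ be a positive integer, let $P_\infty\in X_F(\R)$, and let $P_p\in X_F(\Q_p)$ for each $p\mid b_0b_1(F)$. Then there are $\gg KB^{n+1}V^{-3}$ primitive vectors $\bt$, with $|\bt|\le2B$, whose fibre contains a rational point congruent to $(P_p)$ modulo $b_0$ and within $O(K^{-2})$ of $P_\infty$.
\end{prop}
\begin{proof}
Put $C_1=4/c$, $C_2=C_1+2$ and $J=K^{4C_2+4}$. We use the data with $b\le K^{C_2}$ and with $\cK$ a cube of side $K^{-2}$ centred at a point of $\frac14K^{-2}\Z^{n+4}$. There are $O(K^{C_3})$ of them, with $C_3=(n+5)C_2+2(n+4)$. We put
\[
C_4=(n+4)C_2+1+4(n+3)+(4C_2+4),\qquad C=C_3+2C_4+4 .
\]
Then $J$, $K^{2C_2}$ and $K^3$ are at most $Q$. Note that $K$ is a fixed power of $H$, up to a constant. We discard the forms $F$ having one of the following properties.
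\begin{enumerate}
\item We have $|\cD(F/H)|\le1/K$ or $b_1(F)>K$. By Lemmas \ref{lem:disc} and \ref{lem:series}, this has proportion $\ll K^{-c}+K^{-1/5}$.

\item We have $\cD(F)=0$, or the $s$-part of $\cD(F)$ exceeds $K^{C_1}$ for some $s\le K^2$. Then, for some $s\le K^2$, the integer $\cD(F)$ has a divisor $r\mid s^\infty$ with $K^{C_1}<r\le K^{C_2}$. For each $s$ there are $O(K)$ such integers $r$, by Rankin's trick. By Lemma \ref{lem:disc}, the proportion is $\ll K^{3-cC_1}=K^{-1}$.

\item For some $b\le K^{C_2}$, the form $F$ belongs to the set in Lemma \ref{lem:series}$(ii)$. This has proportion $\ll K^{C_2}J^{-1/4}=K^{-1}$.

\item For one of our data, $|R_\cS(F)-R_\cS^\sharp(F)|>\cN K^{-C_4-1}$. We apply Proposition \ref{prop:var} with $H^\eps\le K$. The proportion is $\ll K^{C_3+2C_4+3}/Q=K^{-1}$.

\item We have $\sum_{\bt}r_{\bt}(F)^2>\cN K^2$, where $r_{\bt}$ counts all admissible zeros above $\bt$. By Lemma \ref{lem:diag}, this has proportion $\ll K^{-2}\log H\ll K^{-1}$.
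\end{enumerate}

Let $F$ be one of the remaining forms, and let $b_0$ and the local points be given. Put $s=b_0b_1(F)\le K^2$, and let $b$ be $s$ times the $s$-part of $\cD(F)$. Then $b\le K^{C_2}$, and $v_p(b)>v_p(\cD(F))$ for all $p\mid b$. We represent each $P_p$ by an element of $\Omega(\Z_p)$, and we let $P^*$ be the resulting class modulo $b$. We normalise $P_\infty$, and choose one of our cubes $\cK$ containing all points within $K^{-2}/4$ of it.

Since $b_1(F)\mid b$ and property 3 fails, Lemma \ref{lem:padic} gives $|\mathfrak S(F)|\ge1/(2J)$. Lemmas \ref{lem:main} and \ref{lem:real} and the choice of $C_4$ then give $|R^\sharp_\cS(F)|\gg\cN K^{-C_4}$. As property 4 fails and $R_\cS(F)\ge0$, we deduce that
\[
R_\cS(F)\gg\cN K^{-C_4}.
\]
Every point counted by $R_\cS(F)$ satisfies the required approximation conditions. By the Cauchy--Schwarz inequality and the failure of property 5, the number of $\bt$ which occur is
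\[
\ge\frac{R_\cS(F)^2}{\sum_{\bt}r_{\bt}(F)^2}\gg\cN K^{-2C_4-2}\ge\frac{K\cN}{Q}\ge KB^{n+1}V^{-3}.\qedhere
\]
\end{proof}

\paragraph{End of the proof of Theorem \ref{THB}.}
We apply Proposition \ref{prop:final} with $\gamma=\min(1/4,\eps/3)$. We have $2B=H^\eta$ and $V^3\le B^\eps$, and a point of $\PP^n(\Q)$ has two primitive representatives. Since $K$ grows like a power of $H$, the theorem follows for any sufficiently small $\delta$.\qed

\paragraph{End of the proof of Theorem \ref{THA}.}
The first assertion is the case $b_0=1$ of Theorem \ref{THB}. We turn to the density.

Each $\rho_v$ is positive, because the form $t_0^{d_{02}}x_0x_2$ has a non-singular zero and so do all nearby forms. If $X_F(\Q_p)=\emptyset$, then by compactness $F$ has no zero in $\Omega(\Z/p^k\Z)$ for some $k$. Then $\sum_{0\le j\le k}A_{p^j}(F)=0$, so some power of $p$ is bad for $F$. Hence $1-\rho_p\ll p^{-5/4}$, and the product $\rho=\rho_\infty\prod_p\rho_p$ converges to a positive number.

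By Lemma \ref{lem:disc}, the implicit function theorem and compactness, solubility over $\Q_v$ is a locally constant property of $F$ outside the null set $\cD(F)=0$. So, for fixed $z$, the proportion of $F$ soluble over $\R$ and over $\Q_p$ for all $p\le z$ tends to $\rho(z)=\rho_\infty\prod_{p\le z}\rho_p$. This bounds from above the upper density of the forms with a rational zero.

Conversely, Lemma \ref{lem:series}$(i)$ shows that, outside a set of proportion $O(z^{-1/4})$, all prime factors of $b_1(F)$ are at most $z$. For such forms, Proposition \ref{prop:final} with $b_0=1$ only requires solubility over $\R$ and at the primes $p\le z$. The lower density is therefore at least $\rho(z)-O(z^{-1/4})$. Letting $z$ tend to infinity shows that the density exists and equals $\rho$.\qed

\begin{thebibliography}{99}

\bibitem{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. \textbf{197} (2023), 1115--1203.

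\bibitem{BMS} T. Browning, L. Matthiesen and A. Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. \textbf{180} (2014), 381--402.

\bibitem{BST} T. Browning, E. Sofos and J. Ter\"av\"ainen, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1}, arXiv:2212.10373.

\bibitem{BZ} T. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem{CT90} J.-L. Colliot-Th\'el\`ene, \emph{Surfaces rationnelles fibr\'ees en coniques de degr\'e 4}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.

\bibitem{CT03} J.-L. Colliot-Th\'el\`ene, \emph{Points rationnels sur les fibrations}, Higher dimensional varieties and rational points (Budapest, 2001), Springer, 2003.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Sur le principe de Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel}, Acta Arith. \textbf{41} (1982), 33--53.

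\bibitem{CTSSD} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces I, II}, J. reine angew. Math. \textbf{373} and \textbf{374} (1987).

\bibitem{CTSD} J.-L. Colliot-Th\'el\`ene and P. Swinnerton-Dyer, \emph{Hasse principle and weak approximation for pencils of Severi--Brauer and similar varieties}, J. reine angew. Math. \textbf{453} (1994), 49--112.

\bibitem{Diao} Y. Diao, \emph{Liouville function, von Mangoldt function and norm forms at random binary forms}, arXiv:2506.18065.

\bibitem{FLS} C. Frei, D. Loughran and E. Sofos, \emph{Rational points of bounded height on general conic bundle surfaces}, Proc. Lond. Math. Soc. \textbf{117} (2018), 407--440.

\bibitem{FS} C. Frei and E. Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.

\bibitem{PV} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, Arithmetic of higher-dimensional algebraic varieties (Palo Alto, 2002), Birkh\"auser, 2004.

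\bibitem{Serre} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\mathrm{Br}_2(\Q(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris \textbf{311} (1990), 397--402.

\bibitem{SS} A. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. \textbf{231} (2023), 673--739.

\end{thebibliography}

\end{document}
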